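\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ch}{\mathcal H}
\newcommand{\dl}{\,d\!\log}
\newcommand{\pf}{\medskip\noindent PROOF: }

\title{Quantum superintegrable surfaces of arbitrary order and the St\"ackel transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify, up to an explicit finite dimensional remainder, the analytic Riemannian surfaces whose Laplace--Beltrami operator is superintegrable. The symmetries may have any order, and no separation of variables is assumed. Through coupling constant metamorphosis the result applies to 2D quantum systems with a scalable potential. The conformal factor is the Calogero potential of a reflection group of rank at most 4 restricted to the null cone, a limit of such potentials, or a polynomial of degree 3, 4 or 5 plus a dihedral Calogero term. Outside the last family, every such metric is St\"ackel equivalent to one of constant curvature, with exactly one exception, attached to the root system $A_4$. The last family contains a superintegrable cubic with symmetries of orders 5 and 6.
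\end{abstract}

\section{Introduction}
Superintegrable systems of 2nd order in two dimensions are completely known. The metrics go back to Koenigs \cite{Koenigs}, and every system is carried to one on a space of constant curvature by the St\"ackel transform, or coupling constant metamorphosis (CCM), \cite{HGDR,BKM,KKM}. In higher order there are many examples, among them the TTW potentials \cite{TTW,KKM10}, the caged oscillators \cite{EV} and the angular Calogero models \cite{FH,CL}. The classification results known to us assume a symmetry of order 1 or 2 and usually fix the order of the other one, \cite{Gravel,MS,Valent}. Without such assumptions, Matveev \cite{Matveev} proved that the bracket of two classical integrals is an algebraic function of the integrals and the Hamiltonian. The general problem is discussed in \cite[\S3.2]{BMMT}.

Kalnins, Miller and Post \cite{KMP} extended CCM to symmetry operators of all orders. Their aim was to learn whether the 2nd order classification, and the reduction to constant curvature, persist in higher order. We answer this for free Hamiltonians on Riemannian surfaces, which by their theorem govern the systems with a scalable potential. The reduction to constant curvature turns out to fail, but only for one metric and possibly within one finite dimensional family. We do not determine which members of that family are superintegrable. Nor do we treat the ``hybrid'' systems of \cite{KMP}, in which part of the potential is tied to $\hbar$.

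We first fix terminology. All questions are local and all coefficients are analytic. In null coordinates $x=x_1+ix_2$, $y=x_1-ix_2$, with momenta $p,q$, we write
\[ g=\lambda\,dx\,dy,\qquad H=\lambda^{-1}\partial_x\partial_y,\qquad \ch=pq/\lambda .\]
We treat $x,y$ as independent complex variables, which are exchanged by conjugation. The curves $x=a$ and $y=b$ are the {\bf null lines}. The metric is {\bf superintegrable} if $H$ commutes with two differential operators whose principal symbols, together with $\ch$, are functionally independent. These symbols are {\bf Killing tensors}, i.e., constants of the motion that are homogeneous polynomials in $p,q$. The term $f p^N$ of a Killing tensor of degree $N$ is its {\bf $x$-symbol}. Here $f$ depends only on $x$. The $y$-symbol is defined in the same way.

Suppose that $H+\alpha U$ is superintegrable with symmetries $\sum_j\alpha^jK_{N-2j}$ whose classical counterparts are independent. By the $N$th order CCM theorem of \cite{KMP}, the metric $(U+t)g$ is then superintegrable for generic $t$. Accordingly, we say that a metric $g$ is {\bf St\"ackel equivalent} to $g_0$ if $g+tg_0$ is superintegrable for all but finitely many small real $t$.

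Section 2 states the results. In Sections 3--6 we show that $g$ is rational on a product of two curves, and that its poles off the null lines are the mirrors of a finite group. Sections 7 and 8 determine the curves and the metric, and Section 9 constructs the symmetries. Several ideas are borrowed. The dimension count that opens Lemma \ref{alg} is from \cite{Matveev}, and Lemma \ref{period} is a monodromy argument in the manner of Ziglin \cite{Ziglin}. Reflection symmetry at a double pole is familiar from locus configurations \cite{CFV}. The null cone model is that of \cite{KMS}, and Dunkl operators were used on the cone in \cite{Somberg}.

\section{The classification}
Give $\C^4$ its standard bilinear form, and parametrize the null cone by the multiples of $\xi=(x+y,\ i(y-x),\ xy-1,\ i(xy+1))$.

\begin{theorem}\label{main}
Let $g$ be a superintegrable Riemannian metric on a surface. Near a generic point, $g$ has one of the following forms in suitable coordinates.
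\begin{enumerate}
\item[\rm I.] For a finite reflection group $W\subset O(4,\C)$,
\[ g=\sum_\alpha c_\alpha\frac{\alpha\cdot\alpha}{(\alpha\cdot\xi)^2}\ d\xi\cdot d\xi ,\]
with one root $\alpha$ for each reflection and $W$-invariant constants $c_\alpha$.
\item[\rm II.] For a rational number $k>0$,
\[ g=\Big(ar^2+b+\frac{c_1}{r^2\cos^2k\theta}+\frac{c_2}{r^2\sin^2k\theta}\Big)(dr^2+r^2d\theta^2).\]
\item[\rm III.] For positive integers $k_1,k_2$,
\[ \lambda=a(k_1^2x_1^2+k_2^2x_2^2)+b+\frac{c_1}{x_1^2}+\frac{c_2}{x_2^2},\qquad\mbox{or else}\qquad \lambda=ax_1+b+\frac{c}{x_2^2}.\]
\item[\rm IV.] $\lambda=P+\sum_{j=1}^n c_j/\ell_j^2$, where $P$ is a polynomial of degree $k\in\{3,4,5\}$, $n$ is zero or divides $k$, and the $\ell_j=0$ are concurrent, equally spaced lines of reflection symmetry of $\lambda$.
\end{enumerate}
Conversely, every metric of type I, II or III is superintegrable.
\end{theorem}

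In type I, the group $A_1^4$ gives the generic 2nd order system on the sphere. The products of $A_1$ with $A_3,B_3,H_3$ give the angular Calogero models.

\begin{corollary}\label{stackel}
Every metric of type I, II or III is St\"ackel equivalent to a metric of constant curvature, except for the constant multiples of the $A_4$ metric
\begin{equation}\label{A4}
\sum_{1\le i<j\le5}\frac{1}{(\xi_i-\xi_j)^2}\ \sum_{l=1}^5d\xi_l^2\qquad\mbox{on the quadric}\quad\sum\xi_l=\sum\xi_l^2=0 .
\end{equation}
This metric is St\"ackel equivalent to no metric of constant curvature.
\end{corollary}

A Riemannian form of (\ref{A4}) is obtained by taking $\xi_2=\bar\xi_1$ and $\xi_3,\xi_4,\xi_5$ real, and choosing the sign. Type IV cannot be omitted: Example \ref{cubic} shows that $\lambda=x_1(9x_1^2+x_2^2)$ is superintegrable.

\section{Algebraicity of the metric}
We use three standard facts, see e.g. \cite{Thompson}. The Killing tensors of degree $N$ form a space of dimension at most $(N+1)(N+2)/2$. They continue analytically wherever the metric is holomorphic and nondegenerate. For a flat metric they are polynomials in the Killing vectors.

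\begin{lemma}\label{growth}
A graded algebra of Killing tensors containing $\ch$ has three independent elements if and only if it has cubic growth, i.e., its part of degree $\le N$ has dimension at least $cN^3$ with $c>0$.
\end{lemma}

\pf Monomials in three independent elements give cubic growth. Suppose instead that all elements are functions of $\ch$ and one element $F$ independent of $\ch$. Then $\ch,F$ are independent on a generic cotangent plane, since otherwise $F^2=h(x,y)\ch^N$ and $h$ is constant. So restriction to that plane is injective, and the growth is at most quadratic. Q.E.D.

\begin{lemma}\label{alg}
The coordinate $x$ can be chosen so that $\lambda$ is algebraic, and so are the coefficients of two Killing tensors $F_1,F_2$ independent with $\ch$.
\end{lemma}

\pf Take $F_1,F_2$ real and put $F_3=\{F_1,F_2\}$. On $\ch=1$ we have $q=\lambda/p$, so the $F_i$ are Laurent polynomials in $p$, and the bracket of constants of the motion is $F_xG_p-F_pG_x$. By the dimension bound, the polynomials of degree $\le N$ in the $F_i$ span a space of dimension $O(N^2)$. Hence $K=\C(F_1,F_2,F_3)$ has transcendence degree 2 and is closed under the bracket.

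Let $L$ be the field generated by the coefficients of the $F_i$. For a $\C$-derivation $\delta$ of $L$, with values in any extension field, set $\delta p=0$ and
\[ \theta_\delta=\frac{\delta s\,\partial_pt-\delta t\,\partial_ps}{\{s,t\}}\,dp .\]
This does not depend on the independent pair $s,t\in K$. The equations of motion give $\theta_{\partial_x}=dp$ and $\theta_{\partial_y}=dq$.

Consider a point of the $p$-line over the algebraic closure of $L$. If its valuation is trivial on $K$, the choice $F_1,F_2$ shows that every $\theta_\delta$ is regular there. Otherwise, since a nontrivial restriction of a divisorial valuation is divisorial, $K$ contains an $s$ vanishing at the point and a $t$ with nonconstant value $\bar t$. Then
\[ \theta_\delta=(-\delta\bar t+o(1))\,ds/\{s,t\}.\]
One of $\partial_x\bar t$, $\partial_y\bar t$ is nonzero. So the order of $\theta_\delta$ is at least the smaller of the orders of $dp$ and $dq$, and is larger exactly when $\delta\bar t=0$. In particular $\theta_\delta$ is regular for $p\ne0,\infty$. At $p=\infty$ the valuation is nontrivial, and $\partial_y\bar t=0$.

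Take this $\bar t$ as the new coordinate $x$, with conjugate $y$, and redefine $p$ and $L$ accordingly. Now $x,y\in L$. A multiple of $s/\{s,t\}$ has the expansion $p+O(1)$ at $p=\infty$. Likewise some element of $K$ is $\lambda/p+O(1)$ at $p=0$, so $\lambda\in L$.

It remains to show that $\delta x=\delta y=0$ implies $\delta=0$. For such $\delta$ the form $\theta_\delta$ is a multiple of $dp/p$. It is odd under $p\to-p$, so it vanishes. Thus $\delta=v(p)\partial_p$ on $K$. The function $v$ is regular at points with trivial valuation, because $F_3\ne0$ there forces some $\partial_pF_i\ne0$. At the other points we use $v=\delta s/\partial_ps$. We find that $v\partial_p$ is regular everywhere and vanishes at $0,\infty$, so $v=cp$. Applying $\delta$ to the element $p+O(1)$ gives $c=0$. Q.E.D.

\section{The operator condition}
The following lemma is the only place in the classification where we need symmetry operators and not merely Killing tensors.

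\begin{lemma}\label{double}
Along a curve that is not a null line, every branch of $\lambda$ is holomorphic or has a double pole. In local null coordinates in which the curve is $x=y$, the coefficient of $(x-y)^{-2}$ is constant.
\end{lemma}

\pf Write a symmetry as $S=P+Q-c+T\partial_x\partial_y$, where $P$ contains only $\partial_x$, $Q$ contains only $\partial_y$, and $P1=Q1=c$. Since $S$ preserves the kernel of $\partial_x\partial_y$, $c$ is constant and $P,Q$ are ordinary differential operators in $x$ and $y$ respectively. So are $\tilde P=\partial_xP\partial_x^{-1}$ and $\tilde Q=\partial_yQ\partial_y^{-1}$. The condition $[H,S]=0$ reads
\begin{equation}\label{op}
\lambda S=(\tilde P+\tilde Q-c+\partial_x\partial_yT)\lambda .
\end{equation}
Every operator is congruent to a unique function modulo operators of the form $\partial_xA+B\partial_y$. Reducing (\ref{op}) in this way gives a linear equation for $\lambda$,
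\begin{equation}\label{BD}
P^t(\lambda)=\tilde Q(\lambda),
\end{equation}
where $t$ denotes the transpose. Transposing (\ref{op}) shows that the adjoint symmetry $S^*=\lambda^{-1}S^t\lambda$ has $\tilde P^t$ in place of $P$. If $P=a\partial_x^N+\cdots$, we replace $S$ by $(S+(-1)^NS^*)/2$. This leaves $a$ unchanged and gives
\[ (-1)^NP^t=\tilde P=a\partial_x^N+\tfrac{N+1}2a'\partial_x^{N-1}+\cdots ,\]
with the same relation between the first two coefficients of $\tilde Q$.

If $P=Q=0$ then $S$ is a symmetry times $H$. By cubic growth and conjugation, there are therefore two symmetries whose operators $P$ have the same order $N\ge1$ and leading coefficients with nonconstant ratio.

Assume that $\lambda$ is singular along a non-null curve. Then it is not a finite sum of products $f(x)h(y)$, so the derivatives $\partial_y^j\lambda$ are linearly independent over functions of $y$. Evaluating (\ref{BD}) at sufficiently many values of $x$, we can solve for the coefficients of $\tilde Q$. They are thus algebraic, as are those of $P$, and (\ref{BD}) continues to a generic point of the curve.

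There put $s=x-y$, $u=(x+y)/2$. Let $\kappa(u)s^\beta$ be the lowest term of the Puiseux series of $\lambda$ in one class of exponents modulo $\mathbb Z$, with $\beta\ne0,1,2,\dots$. The most singular terms of (\ref{BD}) in this class show that $\tilde Q$ also has order $N$ and leading coefficient $a$. The next terms give
\[ \big(a's\partial_s^N+Na\partial_u\partial_s^{N-1}+(N+1)a'\partial_s^{N-1}\big)\kappa s^\beta=0,\]
that is, $(\beta+2)a'\kappa+Na\kappa'=0$. This holds for two nonproportional functions $a$, so $\beta=-2$ and $\kappa'=0$. Q.E.D.

\medskip
Thus $\lambda$ branches only along finitely many null lines. Their complement is a product of punctured spheres. Hence {\it $g$ is rational on $C\times\bar C$, for a compact curve $C$ and its conjugate $\bar C$.}

\section{Scaling limits}
Call a meromorphic metric {\bf admissible} if it has three independent single-valued meromorphic Killing tensors. Our $g$ is admissible, as one sees by taking symmetric functions of the branches of $F_1,F_2$. The same device gives three independent tensors invariant under any finite group of isometries. A Killing tensor with both symbols zero is divisible by $\ch$. So by Lemma \ref{growth} and conjugation, the $x$-symbols of the invariant tensors span a space of dimension at least 2 in some degree, and so do the $y$-symbols.

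Under a scaling $(x,y)\to(\epsilon^ax,\epsilon^by)$ of local coordinates, every meromorphic tensor has a {\bf leading part} as $\epsilon\to0$. Passing to leading parts preserves the dimensions of linear spaces. By Lemma \ref{growth}, the leading part of an admissible metric is admissible, and three independent tensors for it can be found among leading parts.

Near a null line $x=a$, with local coordinate $x$ vanishing at $a$, write
\begin{equation}\label{line}
g=\sum_{j\ge m}x^j\dl x\ dY_j(y),\qquad dY_m\ne0 .
\end{equation}
We call $m=m_a$ the {\bf exponent} of $a$, and put $Y=Y_m$. For generic $a$ the exponent is 1. If $m_a<0$ we call $a$ a {\bf polar point}.

\begin{lemma}\label{flat}
If $g$ is admissible then $m\ne0$ and $Y$ is a rational function on $\bar C$. Let $F$ be a rational Killing tensor of degree $N$. If its $x$-symbol begins with $x^{-i}(xp)^N$, then $i\le N\max(m,0)$. If $m<0$, its $y$-symbol is a polynomial in $p_Y$ and $Yp_Y$.
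\end{lemma}

\pf Scale $x$ alone. The leading part of $g$ is a multiple of $dX\,dY$, with $X=x^m$, or $X=\log x$ if $m=0$. Its Killing tensors are polynomials in $p_X,p_Y$ and $J=Xp_X-Yp_Y$. If $X$ or $Y$ had a period, the single-valued ones would be polynomials in $p_X,p_Y$ only, contrary to admissibility. The weights of $p_X,p_Y,J$ are $-m,0,0$, which gives the bound on $i$. If $m<0$, the $y$-symbol, which has weight 0, belongs to the leading part of $F$, and this lies in $\C[p_Y,J]$. Q.E.D.

\begin{lemma}\label{period}
Let two admissible metrics have the same leading part $g_0$ under some scaling, and let $\psi g_0$ be the leading part of their difference. Let $\gamma$ be a closed loop on a generic complex geodesic of $g_0$, avoiding the singularities of the expansions. Then $\oint_\gamma\psi\,ds$ does not change when the geodesic is varied.
\end{lemma}

\pf For each scaled metric, continuation along $\gamma$ defines a return map on a transversal to the flow in $\ch=1$. Two Killing tensors with independent leading parts are coordinates on this transversal, uniformly for small $\epsilon$, and the map preserves them. So both return maps are the identity. By the variational equation, their difference is to leading order a nonzero multiple of the Hamiltonian vector field of $\oint_\gamma\psi\,ds$. Q.E.D.

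\medskip
The next lemma is a version of Chebyshev's theorem on binomial integrals.

\begin{lemma}\label{cheb}
Let two admissible metrics have the same first term in (\ref{line}), and let their difference begin with $x^j\dl x\,dZ(y)$. If $j/m\notin\mathbb Z$, then
\begin{equation}\label{rad}
Z\in\C[Y]+\sum_{c\in\C}(Y-c)^\kappa\,\C[(Y-c)^{-1}],
\end{equation}
where $\kappa=-j/m$, except that $\kappa=1/2$ if $j/m=1/2$. If $m<0$ and $j/m\in\mathbb Z$, then $Z\in\C[Y]$.
\end{lemma}

\pf Put $\nu=1-j/m$ and $h=dZ/dY$. On the geodesic $x^m=\sigma(Y-t)$, the period in Lemma \ref{period} is a multiple of $\sigma^{1/2-\nu}\oint(Y-t)^{-\nu}h\,dY$. So the integral vanishes if $\nu\ne1/2$, and its $t$-derivative vanishes if $\nu=1/2$. In both cases $(Y-t)^{-\kappa-1}h\,dY$ is exact on the geodesic. If $\nu$ is a positive integer, the residues at $Y=t$ show that $h\in\C[Y]$.

If $\nu\notin\mathbb Z$, there is a primitive $(Y-t)^{-\kappa}k$ with $k$ rational on $\bar C$. Then
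\[ h=(Y-t)\partial_Yk-\kappa k .\]
The poles of $k$ lie at those of $Y$ and $h$, with orders bounded independently of $t$. By linear algebra we may take $k$ rational in $t$, say $k=\sum k_lt^l+\sum k_{c,l}(t-c)^{-l}$. Comparing coefficients gives, for $l\ge1$,
\[ \partial_Yk_{l-1}=(Y\partial_Y-\kappa)k_l,\qquad ((Y-c)\partial_Y-\kappa)k_{c,l}=\partial_Yk_{c,l+1}.\]
By descending induction, $k_l\in\C[Y]$ and $k_{c,l}\in(Y-c)^\kappa\C[(Y-c)^{-1}]$. The remaining equation $h=(Y\partial_Y-\kappa)k_0-\sum_c\partial_Yk_{c,1}$ now gives (\ref{rad}). Q.E.D.

\medskip
By Lemma \ref{flat}, the primitives $\int\lambda(x_0,y)\,dy$ are rational on $\bar C$ for generic $x_0$, and likewise in $x$. We express this by saying that $g$ is {\bf exact}. From now on we replace $C$ by the curve whose function field is generated by the primitives in $x$. We refer to this as the {\bf minimality} of $C$. It implies that no nontrivial automorphism of finite order, acting on one factor of $C\times\bar C$ alone, preserves $g$.

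\section{Mirrors}
A {\bf mirror} is an irreducible polar curve of $g$ that is not a null line. Its {\bf coupling} is the constant in Lemma \ref{double}.

\begin{lemma}\label{mirror}
Every mirror is the graph of an isomorphism $\phi:C\to\bar C$, and the reflection $(x,y)\to(\phi^{-1}y,\phi x)$ preserves $g$.
\end{lemma}

\pf Choose local coordinates in which the mirror is $x=y$. If $\lambda(x,y)-\lambda(y,x)$ is not zero, it has odd order $j\ge-1$ along the mirror. Scale about a generic point of the mirror, and apply Lemma \ref{period} to $g$ and its reflection. Up to constants, $g_0=dx\,dy/(x-y)^2$ and $\psi=(x-y)^{j+2}$. On the geodesic $x=t+\rho z$, $y=t+\rho/z$, the period over $|z|=2$ is a multiple of
\[ \rho^{j+2}\oint(z-1/z)^{j+1}dz/z .\]
This is nonzero and depends on $\rho$, a contradiction. So the local reflection preserves $g$. It exchanges the primitives in $x$ with those in $y$, so by minimality $\phi$ extends to an isomorphism. Q.E.D.

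\medskip
The reflections form a finite set of involutions closed under conjugation. By Dietzmann's lemma they generate a finite group $W$. Its even subgroup $W^+$ acts on each factor. By minimality the projections of $W^+$ onto its images $G\subset{\rm Aut}\,C$ and $\bar G\subset{\rm Aut}\,\bar C$ are isomorphisms. Each $\phi$ preserves exponents.

A {\bf corner} is a point $(a,b)$, with $a$ not polar, that lies on $n\ge1$ mirrors. Choose a coordinate $x$ in which the stabilizer $G_a$ acts linearly, and transfer it to $b$ by one of these mirrors. Since they are permuted by their reflections, the mirrors are $y=\zeta x$, $\zeta^n=1$. Their couplings $c_\zeta$ are equal or alternate between two values. The {\bf period} $d$ of the corner is $n$ in the first case and $n/2$ in the second. It divides $|G_a|$. Near the corner,
\begin{equation}\label{corner}
g=\sum_\zeta\frac{c_\zeta\,\zeta\,dx\,dy}{(\zeta x-y)^2}+\mbox{holomorphic},
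\end{equation}
because reflection symmetry excludes simple poles. For $|x|<|y|$ the sum equals $\sum_{j>0}j\big(\sum c_\zeta\zeta^j\big)(x/y)^j\dl x\dl y$. Only multiples $j$ of $d$ occur here, and $j=d$ does occur. In particular $m_a=m_b\le d$.

\section{Metrics without polar points}
In this section all exponents are positive. An exact form with at most simple poles vanishes, so mirrors exist, and $g$ is determined by its mirrors and couplings. We shall prove that $C=\PP^1$. It then follows that
\[ g=\sum_\phi c_\phi\frac{d\phi(x)\,dy}{(\phi(x)-y)^2}.\]
On the quadric $\PP^1\times\PP^1$, the graphs of M\"obius maps are the sections $\alpha\cdot\xi=0$ with $\alpha\cdot\alpha\ne0$, and our reflections are the orthogonal ones. So $g$ is of type I.

Fix $a\in C$ and let $e=|G_a|$. Every mirror meets the line $x=a$. In (\ref{line}), $Y_j$ can have poles only at corners whose period divides $j$, and it is constant if there are none. So $m$ is the least period on the line. The periods have greatest common divisor 1, because the subgroup of $G_a$ of that order, acting on $x$ alone, preserves all mirrors and couplings.

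\begin{lemma}\label{edge}
Suppose $m>1$. Let $r$ be the least period on the line that is not divisible by $m$, and write $m/r=m'/r'$ in lowest terms.
\begin{enumerate}
\item There are at least as many corners of period $r$ on the line as of period $m$.
\item In Lemma \ref{flat}, $i\le N\,{\rm lcm}(m,r)/(m'+r'-1)$.
\end{enumerate}
\end{lemma}

\pf 1. Compare $g$ with its image under the rotation of $x$ of order $m$. By Lemma \ref{cheb}, $Y_r$ has the form (\ref{rad}) with $\kappa=-r/m$. Its poles are the corners of period $r$, and they have order $r$. At such a corner $(a,b)$, put $c=Y(b)$. Then $Y-c$ has order at least $m_b=m$ at $b$, and (\ref{rad}) forces equality. Every zero of $Y-c$ is a pole of $Y_r$. The poles of $Y$ are the corners of period $m$, and they have order $m$. The claim follows by counting zeros and poles of $Y-c$.

2. At this corner give $x,y$ the weights $r+m$, $r-m$. The holomorphic part of (\ref{corner}) has exponents $\ge m$ in both variables. So the leading part of $g$ is $(A+B)\dl x\dl y$, where $A,B$ are nonzero multiples of $(xy)^m$, $(x/y)^r$. It has weight $2mr$. Let the leading part $F_0$ of $F$ have weight $-mr(N+l)$, so that $i(m+r)\le mr(N+l)$. It suffices to prove that $N\ge l(m'+r'-1)$. After taking a norm and a power we may assume that $l$ is a positive integer, and that $F_0$ is rational in $A,B,xp,yq$.

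Put $xp=\pi_1+\pi_2$, $yq=\pi_1-\pi_2$. On the unit level of the limiting Hamiltonian define
\[ k^2=\pi_1^2-A=\pi_2^2+B,\qquad u_j=\frac{\pi_j-k}{\pi_j+k},\qquad u=u_1^{r'}u_2^{m'} .\]
Then $k,u_1,u_2$ are birational coordinates on a double cover. Along the flow $k$ is constant, and $\log u_1$, $\log u_2$ move with speeds in the ratio $m:-r$. By homogeneity $F_0=k^{-l}f(u)$ with $f$ rational. Since $F_0$ is polynomial in the momenta, $f$ is a Laurent polynomial. At $k=0$ the function $u-1$ has a simple zero, so $f$ vanishes to order $\ge l$ at $u=1$. The symmetry $k\to-k$ gives $f(1/u)=\pm f(u)$. Hence $f$ has a pole of order $\ge l/2$ at $u=0$. As $p\to\infty$, $u$ is of order $k^{-2(m'+r')}$, so $N\ge l(m'+r')-l$. Q.E.D.

\medskip
The $x$-symbol of a $W^+$-invariant tensor of degree $N$ descends to $C/G$. It has order $N-i/e\ge N(1-1/E_a)$ at the image of $a$, where by Lemmas \ref{flat} and \ref{edge}
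\[ E_a=e\quad\mbox{if } m=1,\qquad E_a=\frac em+\frac er-\gcd\Big(\frac em,\frac er\Big)\quad\mbox{if } m>1 .\]
In the second case $e/r$ is smaller than $e/m$ and does not divide it. So $E_a\ge6$ unless $(e/m,e/r)=(3,2)$. In that event $E_a=4$, and $e=6$ because the periods are coprime.

Some such symbol has an additional zero at a prescribed generic point. Counting zeros gives
\[ \sum(1-1/E_a)<2-2\,{\rm genus}(C/G),\]
where the sum runs over the branch points. So $C/G=\PP^1$, and either there are at most two branch points, or the $E_a$ form a triple $(2,2,E)$ or $(2,3,E)$, the latter with $E\le5$. By the Riemann--Hurwitz formula, $C=\PP^1$ unless the orders $e$ are $(2,3,6)$, with $m=2$, $r=3$ at the last point $a$.

In this remaining case $C$ is elliptic. A generator of $G_a$ corresponds in $\bar G$ to a rotation $\tau$ of order 6, whose linear part is inverse to that of the generator. Take its fixed point as the origin of $\bar C$. Every corner on the line $x=a$ has $n\ge2$, so it is fixed by $\tau^2$ or $\tau^3$. At a corner at the origin, the set of slopes is invariant under the cube roots of unity, so the period is divisible by 3. The corners of period 2 are therefore the three points of order 2. Let $t_2$ be one of them. By Lemma \ref{edge} there is a corner $t_3\ne0$ of period 3, which is a point of order 3. Of the six possible slopes, two opposite ones occur at $t_2$ and three equally spaced ones at $t_3$. So there are parallel mirrors through $t_2$ and $t_3$. Reflecting the first in the second produces a corner at $2t_3-t_2$. This point has order 6 and is fixed by neither $\tau^2$ nor $\tau^3$. The contradiction proves that $C=\PP^1$.

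\section{Metrics with polar points}
\subsection{The curve}
For a polar point $a$, write $Y^a$ for the function $Y$ in (\ref{line}).

\begin{lemma}\label{curve}
If there is a polar point $a$, then $\bar C=\PP^1$. In a suitable coordinate, $y=\infty$ is its only polar point, and $Y^a=y^e$ up to constants.
\end{lemma}

\pf Consider the $y$-symbols of the $W^+$-invariant tensors. By Lemma \ref{flat} and L\"uroth's theorem, the ratios of symbols of equal degree generate a field $\C(w)$, contained in every $\C(Y^a)$. The symbols are closed under the bracket, so $\{s,w\}^N/s^{N-1}\in\C(w)$ for a symbol $s$ of degree $N$. This says that $s$ descends to the $w$-line.

Define the {\it depth} of a point of that line as the infimum of ${\rm ord}(s)/N$. By Lemma \ref{flat}, the depth is at least $1-1/e$ under a finite point of the $Y^a$-line of ramification index $e$. It is at least 1 under $Y^a=\infty$ and under each polar point of $\bar C$. As in Section 7, any finite sum of depths is less than 2. So exactly one point has depth $\ge1$, and we put it at $w=\infty$. At most one other point has depth $\ge1/2$, and we call it {\it special}. No finite value of $Y^a$ lies over $w=\infty$, since the symbols cannot all vanish to order $N$ at two points of the $Y^a$-line. Thus $w$ is a polynomial in each $Y^a$, and its only possible critical value is the special point. Such a polynomial is a pure power up to affine changes, so the special point has just one preimage.

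Fix $a$ and put $Y=Y^a$. We claim that $Y:\bar C\to\PP^1$ is an abelian covering. Pass to its Galois closure, and let $\Gamma'$ be the commutator subgroup of the Galois group. Suppose $Y_j$ is the first coefficient in (\ref{line}) not fixed by $\Gamma'$. For $\sigma\in\Gamma'$, Lemma \ref{cheb} places $Y_j-\sigma Y_j$ in an abelian extension of $\C(Y)$, so $\Gamma'$ fixes it. Then $\sigma\mapsto Y_j-\sigma Y_j$ is a homomorphism from a finite group to a vector space, hence zero. This contradiction and minimality prove the claim.

It remains to show that every ramification point $b$ of $Y$, with $Y(b)$ finite, lies over the special point. For then $Y$ has at most one finite branch value, and the lemma follows.

Suppose that $w(b)$ is not special. Let the deck transformation $\iota$, of order $e>1$, generate the stabilizer of $b$. Near $b$, every $Y^{a'}$ is an invertible holomorphic function of $w$, so it is fixed by $\iota$. By Lemma \ref{flat} the depth of $w(b)$ is at least $1-m_b/e$. Hence
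\begin{equation}\label{half}
m_b>e/2 .
\end{equation}
The period of a corner on the line $y=b$ is at least $m_b$. It divides $|\bar G_b|$, which divides $e$ because $w$ is $\bar G$-invariant. So all these periods equal $e$, and $\iota$, acting on $y$ alone, preserves the mirrors and couplings. Therefore $g-\iota^*g$ has no poles on mirrors. It is nonzero and exact, so it has a pole along some line $x=a'$, with $a'$ polar.

Apply Lemma \ref{cheb} on that line, where $0<j/m<1$. The function $Z$ is holomorphic at $b$ and is not fixed by $\iota$. By (\ref{rad}), this requires $\kappa=1/2$ and a term $(Y^{a'}-Y^{a'}(b))^{1/2}$ in $Z$. That term has order $e/2$ at $b$, contradicting (\ref{half}). Q.E.D.

\subsection{Homogeneous polynomials}
\begin{lemma}\label{hom}
Let $\lambda$ be a real homogeneous polynomial of degree $k\ge1$ containing $x^k$, and let $\lambda\,dx\,dy$ have three independent rational Killing tensors. Then $k\le5$. If $k=2$, then $\lambda$ is, after a rotation, a multiple of $k_1^2x_1^2+k_2^2x_2^2$ with distinct coprime positive integers $k_j$. If a homogeneous rational Killing tensor has $x$-symbol $x^ap^N$, then $2a\le N$.
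\end{lemma}

\pf Work on the normal threefold $\Sigma:\ pq=\lambda$, with the flow $\dot x=q$, $\dot y=p$, $\dot p=\lambda_x$, $\dot q=\lambda_y$. The polar divisor of a constant of the motion is invariant, and no divisor over $\lambda=0$ is invariant. So the Killing tensors restrict to polynomials on $\Sigma$. Give $x,y$ weight 1 and $p,q$ weight $k/2$. For $k\le2$ we use Cartesian momenta, normalized so that $p_1^2+p_2^2=\lambda$. The two {\it ends} of this conic are $p_1/p_2\to\pm i$. The tensor $F$ in the statement grows like $x^ap^N$ at one end, and with degree at most $N$ at the other.

{\it Case $k=1$.} Take $\lambda=x_1$. Then $F$ is a multiple of $p_2^l\prod_j(x_2-2p_1p_2-\gamma_jp_2^2)$. Each factor in the product has degree 2 at both ends, with constant leading coefficient, unless $\gamma_j=\pm2i$. In that event it tends to a linear function of position at one end. There are $a$ factors bounded at the first end, hence at least $a$ bounded at the second. So $N\ge2a$.

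{\it Case $k=2$.} The frequencies are distinct because $x^2$ occurs. The trajectories are algebraic, so the frequencies are nonzero and commensurable. Take $\lambda=k_1^2x_1^2+k_2^2x_2^2$, and put $n=k_1+k_2\ge3$ and
\[ \mu=p_1^2-k_1^2x_1^2,\qquad u=(p_1+k_1x_1)^{k_2}(p_2-k_2x_2)^{k_1}\mu^{-n/2}.\]
Expanding in the eigenfunctions $p_j\pm k_jx_j$ of the flow gives $F=\mu^{(a+N)/2}f(u)$. Here $f$ contains only powers $u^j$ with $n|j|\le a+N$ and $nj\equiv a+N$ mod 2. At the first end $u$ tends to some $u_0\ne0$, with error of exact order $1/p$. So $f$ vanishes to order $a$ at $u_0$. It vanishes at least to that order at $-u_0$: for odd $n$ by parity, and for even $n$ because $-u_0$ is the limit at the other end. Thus $an\le a+N$, and $2a\le N$.

{\it Case $k\ge3$.} The symplectic form has weight $h=1+k/2$. Let $\eta$ be its contraction with the weighted Euler field. It vanishes only where that field is parallel to the flow. This requires $xp=yq$ and $x\lambda_x=y\lambda_y$, so it does not happen along a divisor. By L\"uroth's theorem, the rational constants of the motion of weight 0 that are even in the momenta form a field $\C(\varphi)$. The form $\eta$ is proportional to $d\varphi$. An even constant of the motion of weight $dh$, with $d$ even, is therefore
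\[ F=s(\varphi)\,(\eta/d\varphi)^d .\]
The tensor $s(\varphi)(d\varphi)^{-d}$ on $\PP^1$ has orders $o_b$ with $\sum o_b=2d$. Along a component of multiplicity $t$ of the fiber $\varphi=b$, the order of $F$ is $d+t(o_b-d)$. Let $t_b$ be the largest multiplicity in that fiber. Then $F$ is a polynomial exactly when $o_b\ge d(1-1/t_b)$ for all $b$. There are two independent polynomials, so $\sum(1-1/t_b)<2$.

Suppose that at most two $t_b$ exceed 1, or that they form a triple $(2,2,t)$. Then there is a polynomial $F\ne0$ with $d=2$. Its weight forces $F=\alpha x^2p^2+\beta y^2q^2+V(x,y)$, and the Bertrand--Darboux condition is
\[ \alpha(x\partial_x)^2(xy\lambda)=\beta(y\partial_y)^2(xy\lambda).\]
The terms $x^k$ and $y^k$ give $\alpha=\beta=0$, hence $F=0$, a contradiction. So the triple is $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

At a point $x=y=q=0$, $p\ne0$, the surface $y=0$ is transversal to the flow. On it $\varphi$ is a rational function of $x^k/p^2$. So the trajectories through $x=y=q=0$ sweep out a component of a fiber whose multiplicity $t$ is divisible by $k$. Hence $k\le5$.

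Finally, a power of the given $F$ has the form above, so we may assume $F$ does. Its order along this component is $a$. The other two multiple fibers give $o_b\le2d-d/2-2d/3$. Therefore $a\le d-td/6\le d/2$. Since $dh=a+Nk/2$, we also have $d\le N$. Q.E.D.

\subsection{The Newton polygon}
By Lemma \ref{curve}, the mirrors are graphs of affine maps. They pass through a fixed point of $W$, which we may take to be real. If $e>1$ the origin is fixed, as $W$ preserves the leading terms on the polar lines. If $e=1$ we translate the fixed point to the origin. The slopes have equal modulus, and the set of mirrors is stable under conjugation, so the mirrors are real lines. Thus
\[ g=g_M+\sum_{j,l\ge1}c_{jl}\,x^jy^l\dl x\dl y,\qquad c_{lj}=\bar c_{jl},\]
where $g_M$ is the sum in (\ref{corner}), the second sum is finite, and $W$ preserves both. Let $m$ now denote the highest power of $x$. It occurs only in the monomial $x^my^e$, and $e\le m$ by symmetry.

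In Lemma \ref{cheb}, a Laurent polynomial $Z$ can contain only the radical with $c=0$. So that lemma takes the following form.

\medskip\noindent
$(*)$ {\it Suppose two admissible metrics begin with $x^my^e$ at $x=\infty$, and the first term of their difference is a Laurent polynomial containing $x^jy^l$ with $e\nmid l$. Then $j/m+l/e\le0$ or $(j,l)=(m/2,e/2)$.}

\medskip
Among the monomials of highest total degree, let $x^Ay^B$ have the largest $A$, so $A\ge B$. We claim that $(A,B)=(m,e)$. Otherwise an edge of the Newton polygon leads from $(A,B)$ to points $(j,l)$ with $A<j<2A$ and $0<l<B$. The terms on this edge form a leading part of $g$, hence an admissible metric. Comparing it with the flat metric $x^Ay^B\dl x\dl y$ along $y=\infty$ contradicts $(*)$.

{\it Case $m=e$.} We compare $g$ with its first term, and then with the oscillator metric
\[ \big(a(xy)^m+b(xy)^{m/2}\big)\dl x\dl y ,\]
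where $a,b$ are the corresponding coefficients of $g$. Any other monomial has $0<j,l<m$, so $(*)$ excludes it. In polar coordinates for $x^{m/2}$, the metric is of type II.

{\it Case $m>e$.} Let $\iota$ be the rotation of $y$ of order $e$, and let $g_0$ be the part of $g$ of total degree $m+e$. By $(*)$, $\iota^*g_0=g_0$, and similarly in $x$. So $g_0$ satisfies Lemma \ref{hom} in the coordinates $x^e$ and $Y=y^e$, with $k=m/e-1$.

We show that $e=1$. Otherwise $g-\iota^*g\ne0$ by minimality. Its first term at $x=\infty$ cannot come from $g_M$, because the monomials $x^{-l}y^l$ have $l/e-l/m>0$. So by $(*)$, $g$ contains $x^{m/2}y^{e/2}$. By Lemma \ref{flat}, all $y$-symbols of degree $N$ then vanish to order $\ge N/2$ at $Y=0$. Some rational tensor $F$ therefore has a $y$-symbol of degree $>N/2$ in $Y$. Give $x^e,Y$ weight 1 and their momenta weight $-1$. The leading part of $F$ at infinity has weight $>-N/2$. But after taking a norm, it is a power of the Hamiltonian of $g_0$, which has degree 2 and weight $-k-2$, times a tensor with a nonzero symbol. By Lemma \ref{hom} its weight is $\le-N/2$, a contradiction.

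So $\lambda$ is a $W$-invariant polynomial of degree $k\le5$ plus the mirror terms. Invariance of $x^k$ shows that the number of mirrors, if there are any, divides $k$. For $k=1$ a mirror must be parallel to the gradient. For $k=2$ it must be a principal axis. These cases give type III, and $k=3,4,5$ give type IV. This proves the first part of Theorem \ref{main}.

\section{Operator symmetries and the St\"ackel transform}
\subsection{Existence of the symmetries}
For type I, consider the Dunkl operators $\nabla_v=\partial_v-\sum_\alpha\kappa_\alpha\frac{\alpha\cdot v}{\alpha\cdot\xi}s_\alpha$ on $\C^4$. We use two facts from \cite{FH}. The angular momenta $(u\cdot\xi)\nabla_v-(v\cdot\xi)\nabla_u$ commute with $\nabla^2$, with $\xi\cdot\xi$ and with the Euler operator. On $W$-invariant functions, $\nabla^2$ acts as
\[ {\cal L}=\Delta-\sum_\alpha\kappa_\alpha(\kappa_\alpha-1)\frac{\alpha\cdot\alpha}{(\alpha\cdot\xi)^2}.\]
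So a $W$-invariant polynomial of degree $N$ on $so(4)$, symmetrized in the angular momenta, gives a differential operator commuting with $\cal L$, $\xi\cdot\xi$ and the Euler operator. It has degree $\le N$ jointly in the derivatives and the $\kappa_\alpha$. Average it over $\kappa_\alpha\to1-\kappa_\alpha$ on each orbit, and put $\kappa_\alpha(\kappa_\alpha-1)=4Ec_\alpha$. The result is $\sum_jS_jE^j$, with $S_j$ of order $\le N-2j$ and the same principal symbol.

In dimension 4, $\Delta$ acts on functions of degree 0 on the null cone, and there $\cal L$ becomes $\lambda(H-E)$. Thus $\sum_j S_jH^j$ preserves every eigenspace of $H$, and so commutes with $H$. This is the operator CCM of \cite{KMP}. On $q=0$ the principal symbols include the $W^+$-invariant polynomials on the nilpotent cone of one summand $sl(2)$ of $so(4)$. Two of these are independent, and $\ch$ vanishes simply on $q=0$. Hence $g$ is superintegrable.

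For a product of two dihedral groups and $x=e^{t+i\theta}$, the conformal factors relative to $dt^2+d\theta^2$ span the space with basis
\[ \sinh^{-2}k_1t,\quad\cosh^{-2}k_1t,\quad\sin^{-2}k_2\theta,\quad\cos^{-2}k_2\theta .\]
Under the translation $t\to+\infty$ this space tends to family II. Under scaling about $t=\theta=0$ it tends to the first family in III. Translating $x_1$ to infinity then gives the second. The symmetries of order $\le N$ solve a linear system of finite type, so their dimension cannot drop in a limit. The cubic growth is uniform in the couplings, and Lemma \ref{growth} completes the proof of Theorem \ref{main}. (For II and III see also \cite{KKM10,EV}.)

\begin{example}\label{cubic}
Let $\lambda=(x+y)(x+2y)(2x+y)=2x_1(9x_1^2+x_2^2)$. Write $[c_0,\dots,c_n]$ for $\sum c_jx^{n-j}y^j$, and let a bar exchange $(x,p)$ with $(y,q)$. Put
\begin{align*}
\sigma_5={}&p^5-\tfrac53E[8,18,21,7]p^3-5E[8,9]p\\
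&+\tfrac14E^2[223,1280,3000,3920,3055,1272,210]p,\\
\sigma_6={}&xp^6-\tfrac16E[46,228,273,98,3]p^4-\tfrac14E[332,588,161]p^2\\
&+\tfrac1{36}E^2[841,8832,32112,55552,49797,22896,4690,240]p^2 .
\end{align*}
For $\sigma=\sum f_np^n$ define
\begin{align*}
D_n={}&\partial_yf_{n-1}+\big(E\lambda\partial_x+(n+1)E\lambda_x-\tfrac14\partial_x^2\partial_y\big)f_{n+1}\\
&+\tfrac18(n+1)(n+2)E\big(\lambda_{xx}\partial_x+\tfrac{n+3}3\lambda_{xxx}\big)f_{n+3}.
\end{align*}
Direct substitution gives $D_n=0$ for $n\ge2$ in both cases. For $\sigma_5$, $D_0$ is symmetric in $x,y$. For $\sigma_6$, the equation $D_1=0$ has a symmetric polynomial solution $f_0$.

Let $S$ be the Weyl ordered operator, with $p=\partial_x$, $q=\partial_y$, whose symbol is $\sigma_5-\bar\sigma_5$ or $\sigma_6+\bar\sigma_6+f_0$. Form $R$ with the same sign from $\sum_{n\ge1}\partial_xf_n\,p^{n-1}$ and its bar. By the Moyal formula, the identities above say that $L=\partial_x\partial_y-E\lambda$ satisfies
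\[ L(S-R/2)=(S+R/2)L .\]
Replacing $E$ by $H$ on the right in $S-R/2$ gives symmetries of $H$ of orders 5 and 6. Their $x$-symbols are $p^5$ and $xp^6$, so the metric is superintegrable.
\end{example}

\subsection{Proof of Corollary \ref{stackel}}
Families II and III are linear and contain a flat metric. In type I, suppose that an orbit of mirrors consists of the graphs of a finite M\"obius group $\Gamma$, with quotient map $w$. Its contribution is a multiple of
\[ \sum_{\gamma\in\Gamma}\frac{d\gamma(x)\,dy}{(\gamma(x)-y)^2}=\frac{dw(x)\,dw(y)}{(w(x)-w(y))^2},\]
which has constant curvature. This applies to any orbit in a factor of $W$ of rank $\le2$, with $\Gamma$ cyclic. It also applies to the root systems $D_4$ and $H_4$, which are the binary tetrahedral and icosahedral groups of quaternions. We need such an orbit that is stable under conjugation.

If $W$ has rank $<4$, we adjoin a real root orthogonal to all the others. In rank 4, conjugation acts on the Euclidean span of the roots as a reflection, since the real form has signature $(3,1)$. If $W$ is reducible, then either it is $A_1$ times an irreducible group, or this reflection fixes a factor of rank $\le2$. Each of $D_4,B_4,F_4,H_4$ has an orbit of type $D_4$ or $H_4$, preserved by every reflection normalizing $W$. Only $A_4$ remains.

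For $A_4$, $W^+$ acts on each ruling of the quadric as the simple icosahedral group. The ruling is the minimal curve $C$. Indeed, two points identified by the primitives have the same poles, so they differ by an element of that group which permutes the ten mirrors freely. Such elements form a normal subgroup of order dividing 10, which is trivial. In particular $g$ does not have constant curvature, since such metrics have at most one mirror.

Suppose $g$ is St\"ackel equivalent to $g_0$ of constant curvature. The primitives of $g_0$ are rational in some coordinate $x_0$. Any two primitives of $g+tg_0$ are algebraically dependent. If $x,x_0$ were algebraically independent, the vanishing of the Jacobian would make $\lambda(x,y)/\lambda(x,y')$ independent of $x$, and $g$ would be flat. So the primitives of $g$ and $g_0$ together define a curve $C'$ covering $C$.

For generic $t$, $C'$ is the minimal curve of $g+tg_0$. To see this, note that the polar curves do not depend on $t$, which leaves finitely many possible identifications of points. One that occurs for two values of $t$ applies to $g$ and $g_0$ separately, so it is trivial.

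By Sections 6--8, $C'=\PP^1$, and the lifts of the ten mirrors are graphs of isomorphisms. They generate a finite M\"obius group mapping onto the icosahedral group, with kernel of order at least $\deg(C'\to C)$. By the list of finite M\"obius groups, $C'=C$ and the group $G$ of $g+tg_0$ is icosahedral. So its reflection group is again the symmetric group $S_5$. Since $G$ has no fixed point, there is no polar point, and $g+tg_0$ is of type I. The only odd involutions of $S_5$ are the ten transpositions, and they are conjugate. Hence $g_0$ is a multiple of $g$, a contradiction. Q.E.D.

\section{Conclusions and outlook}
For free quantum Hamiltonians on Riemannian surfaces, and so for scalable potentials, the 2nd order classification has a counterpart in all orders. The single generic system $A_1^4$ is replaced by all finite reflection groups of rank at most 4. The St\"ackel transform reduces these systems and their limits II and III to constant curvature, except for $A_4$.

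Type IV is left open beyond Example \ref{cubic}. What remains there is to decide which members of one finite dimensional family are superintegrable, and which of those come from constant curvature. Hybrid systems need a new idea. They do not satisfy the linear equation (\ref{BD}), and they include the Painlev\'e potentials of \cite{Gravel}.

\end{document}
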